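# The oracle complexity of convex finite sums: log log n passes are necessary, and no problem constants need be known

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the randomized oracle complexity of minimizing an average of $n$ smooth convex functions. The best known bounds were $\Omega(n+\sqrt{nLR^2/\varepsilon})$ and $O(n\log\log n+\sqrt{nLR^2/\varepsilon})$. We prove that the $n\log\log n$ term is necessary for every randomized algorithm, even with proximal queries. Accuracy $LR^2/n$ costs exactly $(1+o(1))\,n\log_2\log n$ queries. For fixed $k$, with a budget strictly between $k$ and $k+1$ passes over the data, the optimal error is of order $LR^2n^{-(1-2^{-k})}$.

We obtain matching bounds for every Hölder exponent and every accuracy below a constant fraction of the trivial one. We also give an algorithm on $\mathbb R^d$ that knows neither the exponent, nor the smoothness constant, nor the distance to a solution. It attains the optimal complexity for every positive exponent in the high-accuracy range.

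## 1. Introduction

### Setting

Let $n\ge2$, $\nu\in[0,1]$ and $H,R>0$. An *instance* is a function $F=\frac1n\sum_{i=1}^nf_i$ on a Euclidean space of any dimension, such that:

- each $f_i$ is convex and $\|\nabla f_i(x)-\nabla f_i(y)\|\le H\|x-y\|^\nu$ for all $x,y$;
- $F$ has a minimizer $x^*$ with $\|x^*\|\le R$.

For $\nu=0$ the inequality is required for all subgradients. For $\nu=1$ we write $L=H$.

A *query* $(i,x)$ returns $f_i(x)$ and $\nabla f_i(x)$. A *pass* is $n$ queries. Algorithms may be randomized and adaptive, and may query arbitrary points. Let $N^*(\varepsilon)$ be the least number of queries with which some algorithm, on every instance, outputs $\hat x$ satisfying $F(\hat x)-F^*\le\varepsilon$ with probability at least $2/3$.

Our main lower bound also allows *proximal queries*. Here the algorithm submits $i$ and a proper closed strongly convex function $\chi$. It receives $y=\arg\min(f_i+\chi)$, $f_i(y)$ and $\nabla f_i(y)$. An ordinary query is the case where $\chi$ is the indicator of a point.

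### Previous results

**Smooth finite sums.** Woodworth and Srebro [21] proved the lower bound $\Omega(n+\sqrt{nLR^2/\varepsilon})$. Accelerated versions of SVRG [9] reached $O(n\log n+\sqrt{nLR^2/\varepsilon})$ [1, 11]. The VRADA method of Song, Jiang and Ma [19] improved this to
$$O\big(n\log\log n+\sqrt{nLR^2/\varepsilon}\big).$$
The term $n\log\log n$ recurs in later methods [6, 14, 18] and is still present in [20, Table 82]. To my knowledge, no lower bound better than $\Omega(n)$ was known at accuracy $LR^2/n$.

**Universal methods.** Rodomanov, Jiang and Stich [18] showed that an accelerated SVRG method with AdaGrad stepsizes uses
$$O\Big(n\log\log n+\big(n^\nu HR^{1+\nu}/\varepsilon\big)^{2/(1+3\nu)}\Big)\tag{1}$$
queries without knowing $\nu$ or $H$. Their method needs a bounded domain of known diameter $O(R)$, and they leave open the removal of this requirement.

Nesterov's universal method [15] needs no diameter. It uses full gradients, which multiplies the second term of (1) by $n^{(1+\nu)/(1+3\nu)}$. For general stochastic oracles, diameter-free accelerated methods lose logarithmic factors and need further assumptions [10, 22]. In that setting, not knowing both the distance and the gradient scale has a polynomial price [2, 5].

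### Results

With the convention $0^0=1$, put
$$q=\frac{\nu}{1+\nu},\qquad \alpha_k=\frac{1+\nu}{2}(1-q^k),\qquad \varepsilon_n=HR^{1+\nu}n^{-(1+\nu)/2}.$$
In the smooth case $\alpha_k=1-2^{-k}$ and $\varepsilon_n=LR^2/n$.

**Theorem 1 (the value of each pass).** Let $k\ge0$ and $m\ge1$ be integers.

(a) Suppose $m<n$. For every algorithm making at most $(k+1)m$ queries, proximal ones included, there is an instance on which, with probability at least $0.99$,
$$F(\hat x)-F^*>16^{-k-3}\Big(1-\frac mn\Big)HR^{1+\nu}n^{-\alpha_k}.$$

(b) There is an algorithm that knows $R$ but not $\nu$ or $H$, makes $k(n+m)$ queries, and achieves
$$\mathbb E F(\hat x)-F^*\le144\,HR^{1+\nu}m^{-\alpha_k}.$$

Fix $k$ and $\delta\in(0,\frac12)$, and let $n$ be large. For every budget between $(k+\delta)n$ and $(k+1-\delta)n$, the minimax expected error is therefore $\Theta(HR^{1+\nu}n^{-\alpha_k})$. In the smooth case the optimal error is a staircase,
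$$LR^2,\quad LR^2n^{-1/2},\quad LR^2n^{-3/4},\quad LR^2n^{-7/8},\ \dots,$$
with a drop at each whole number of passes. For any fixed number of passes beyond the first, this exceeds the previous lower bound $\Omega(LR^2/n)$ by a power of $n$. For $\nu=1$, the exponents in (b) are already attained in [19].

Now define
$$k_*=\min\Big\{k\ge1:\ n^{(1+\nu)q^k/2}\le2+\frac{\varepsilon}{\varepsilon_n}\Big\},\qquad K_*=\Big(\frac{\varepsilon_n}{\varepsilon}\Big)^{2/(1+3\nu)}.$$

**Theorem 2 (the complexity).** For all $n\ge2$, $\nu\in[0,1]$ and $0<\varepsilon\le2^{-13}HR^{1+\nu}$,
$$N^*(\varepsilon)=\Theta\big(n(k_*+K_*)\big),$$
with absolute implied constants. Moreover, for an absolute constant $C$,
$$n\big(k_*-C\log(2k_*)\big)\le N^*(\varepsilon)\le n\big(k_*+C\sqrt{k_*}+CK_*\big).$$

For $\nu>0$ and $\varepsilon\le\varepsilon_n$ we have $k_*=\log\log n/\log(1+1/\nu)+O(1)$. Also, $nK_*$ is the second term of (1). So in this range VRADA and, for each fixed $\nu>0$, the method of [18] are optimal, including their $\log\log n$ terms. For $\nu=1$,
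$$N^*(LR^2/n)=(1+o(1))\,n\log_2\log n.$$

**Theorem 3 (no problem constants).** There is an algorithm whose only parameter is $\varepsilon$ with the following property. On every instance, with $T=HR^{1+\nu}/\varepsilon$, with probability at least $0.9$ its best point so far is $\varepsilon$-optimal after
$$O\Big(n\log\log(16+T)+(n^\nu T)^{2/(1+3\nu)}\Big)$$
queries. The implied constant is absolute.

Since $\log\log(16+T)=O(\log\log(16+n)+K_*)$, this achieves (1) with no bounded domain and no estimate of $R$. By Theorem 2 it is optimal for every fixed $\nu>0$ and all $\varepsilon\le\varepsilon_n$.

### Ideas and credit

In the lower bound, each of $k+1$ secret directions is split into $n$ shares that almost cancel. Even most of the shares reveal little about the direction. The shares of the next direction lie behind a convex gate, which opens only at points correlated with the current direction. Each direction thus costs a full pass. The weights of the gates reproduce, in the smooth case, the recursion $\Delta\mapsto\sqrt{\Delta/n}$ found in analyses of SVRG.

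Hidden random directions and truncated oracles are standard tools [21]. Convex walls that conceal a function appear in [3]. Peng, Tang and Jia spread a weak hidden signal over all components [16] and use flat regions that grow with the query norm [17], in lower bounds for nonconvex problems. Section 5 uses the smoothing method of Guzmán and Nemirovski [8].

Section 4 analyzes AdaSVRG [7] with short epochs. The solver of Section 6 uses the coupling of [19, 23] and a stochastic lower model in the spirit of [12]. Its key feature is that the error of this model can be bounded from observed quantities alone. The search in Section 8 borrows doubly exponential growth from [4], and the use of regularization to estimate distance from [13].

## 2. A Hölder inequality

**Lemma 1.** Let $f$ be a component of an instance. Put $g=\nabla f(x)-\nabla f(y)$ and $\beta=f(y)-f(x)-\langle\nabla f(x),y-x\rangle$. Then:

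(a) $\|g\|\le2H^{1-q}\beta^q$.

(b) If $r>0$ and $\omega\ge Hr^{1+\nu}$, then $r^2\|g\|^2\le4\omega(\beta+\omega)$.

*Proof.* For every vector $w$,
$$f(x)+\langle\nabla f(x),y+w-x\rangle\le f(y+w)\le f(y)+\langle\nabla f(y),w\rangle+H\|w\|^{1+\nu}.$$
Hence $t\|g\|\le\beta+Ht^{1+\nu}$ for all $t\ge0$. For (a), take $t=(\beta/H)^{1/(1+\nu)}$, or let $t\downarrow0$ if $\beta=0$. For (b), use $Ht^{1+\nu}\le\omega(1+t^2/r^2)$ and take $t=r^2\|g\|/(2\omega)$. ∎

We also use rescaling. Given an instance with constants $H_0,R_0$, the functions $\frac H{H_0}(R/R_0)^{1+\nu}f_i(R_0x/R)$ form an instance with constants $H,R$. All errors are multiplied by $HR^{1+\nu}/(H_0R_0^{1+\nu})$.

## 3. Proof of Theorem 1(a)

Put $\theta=\frac14\sqrt{1-m/n}$ and $\gamma=\theta/\sqrt n$. The block dimension $d>n$ will be chosen large.

### 3.1 Sharing a direction

Let $U=(u_1,\dots,u_n)$ be a uniformly random orthonormal $n$-tuple in $\mathbb R^d$. Define the *secret* $v$ and its *shares* $s_i$ by
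$$v=\frac1{\sqrt n}\sum_iu_i,\qquad s_i=u_i-\frac{1-\theta}{\sqrt n}\,v.$$
Then $\|v\|=1$, and direct calculation gives
$$\frac1n\sum_is_i=\gamma v,\qquad\langle s_i,v\rangle=\gamma,\qquad\langle s_i,s_l\rangle=\mathbf 1_{i=l}-\frac{1-\theta^2}{n}.\tag{2}$$
In particular $\|s_i\|\le1$.

**Lemma 2.** Fix $I\subset\{1,\dots,n\}$ with $|I|\le m$, and let $y$ be a function of $(s_i)_{i\in I}$. Then
$$\Pr\big(\langle v,y\rangle>\|y\|/3\ \big|\ (s_i)_{i\in I}\big)\le\frac{144}{d-n}.$$
Also, if $(i,y)$ is independent of $U$, then $\Pr(|\langle s_i,y\rangle|>\gamma\|y\|/3)\le9/(\gamma^2d)$.

*Proof.* Let $w=\sum_{i\in I}a_is_i$ and $a=\sum_{i\in I}a_i$. By (2) and Cauchy–Schwarz, $\|w\|^2\ge a^2(1/m-1/n)$. Therefore
$$\langle v,w\rangle^2=\gamma^2a^2\le\frac{\theta^2m}{n-m}\|w\|^2\le\frac{\|w\|^2}{16}.$$
So the projection of $v$ onto the span of these shares has norm at most $1/4$.

Let $v^\perp$ be the remaining part of $v$. Given these shares, its law is invariant under orthogonal maps of their orthogonal complement. That space has dimension at least $d-n$, so $\langle v^\perp,y\rangle$ has conditional second moment at most $\|y\|^2/(d-n)$. Chebyshev's inequality at level $\|y\|/12$ proves the first claim.

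The second claim follows in the same way from $\mathbb E[\langle s_i,y\rangle^2\mid i,y]\le\|y\|^2/d$. ∎

### 3.2 A convex gate

Let $h(t)=\max_{0\le p\le1}(pt-p^2/2)$. Thus $h(t)=0$ for $t\le0$, $h(t)=t-\frac12$ for $t\ge1$, and $h'(t)$ is the projection of $t$ onto $[0,1]$.

For vectors $v,s$ of norm at most $1$, define the following functions of $(y,y')\in\mathbb R^d\times\mathbb R^d$:
$$u=\langle v,y\rangle-\langle s,y'\rangle,\qquad c=\sqrt{1+\tfrac14\|y\|^2+\gamma^2\|y'\|^2},\qquad G_{v,s}=c+h(u-c).$$
The function $c$ does not depend on $v$ or $s$.

**Lemma 3.**

(i) $G_{v,s}$ is convex, and its gradient is $\nu$-Hölder with constant $4$.

(ii) $G_{v,s}\ge u-\frac12$, with equality where $u\ge c+1$.

(iii) If $\langle v,y\rangle\le\|y\|/3$ and $|\langle s,y'\rangle|\le\gamma\|y'\|/3$, then $G_{v,s}=c$ in a neighborhood of $(y,y')$.

*Proof.* We have $G_{v,s}=\max_{0\le p\le1}[pu+(1-p)c-p^2/2]$. This gives convexity and (ii).

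Next, $\nabla G_{v,s}=p\nabla u+(1-p)\nabla c$ with $p=h'(u-c)$. Here $\nabla u$ is constant with norm at most $\sqrt2$, while $\nabla c$ has norm at most $\frac12$ and is $\frac14$-Lipschitz. So $\nabla G_{v,s}$ has norm at most $\sqrt2$ and is Lipschitz with constant $\frac14+(\sqrt2+\frac12)^2<4$. Since $\min(4t,2\sqrt2)\le4t^\nu$, (i) follows.

Under the hypotheses of (iii), $u\le\frac23\cdot\frac{\|y\|}2+\frac13\cdot\gamma\|y'\|<c$. This strict inequality persists in a neighborhood. ∎

### 3.3 The instance

Take independent copies $U_0,\dots,U_k$ of $U$, with secrets $v_j$ and shares $s_{j,i}$. Put
$$\omega_j=\gamma^{1-q^j}\in[\gamma,1],\qquad\Delta_j=8^{-j}\omega_j^{1+\nu}.$$
Since $\omega_{j+1}^{1+\nu}=\gamma\omega_j^\nu$, we have
$$\Delta_0=1,\qquad\Delta_{j+1}=\frac{\gamma\Delta_j}{8\omega_j}.\tag{3}$$
For $x=(x_0,\dots,x_k)\in(\mathbb R^d)^{k+1}$, define
$$f_i(x)=-\frac{\langle s_{0,i},x_0\rangle}{\gamma}+\sum_{j=0}^{k-1}\Delta_j\,G_{v_j,\,s_{j+1,i}}\Big(x_j,\frac{x_{j+1}}{8\omega_j}\Big)+\Delta_k\,h(\|x_k\|).\tag{4}$$

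**Smoothness.** Each $f_i$ is convex. The linear map feeding gate $j$ has norm at most $1/\omega_j$. That term therefore has Hölder constant at most $4\Delta_j\omega_j^{-1-\nu}=4\cdot8^{-j}$. The gradient of $h(\|\cdot\|)$ is the projection onto the unit ball, so the last term contributes at most $2\cdot8^{-k}$. The total is less than $H_0=5$.

**The minimum.** Apply Lemma 3(ii) to every gate and average over $i$. By (2) and (3) the linear terms telescope, giving
$$F(x)\ge-\frac12\sum_{j<k}\Delta_j+\Delta_k\big[h(\|x_k\|)-\langle v_k,x_k\rangle\big].\tag{5}$$
The bracket is at least $-\frac12$.

At $x^*=(4v_0,\dots,4v_k)$ the bracket equals $-\frac12$. At this point gate $j$ of every component has $\langle s,y'\rangle=\gamma\|y'\|=\gamma/(2\omega_j)\le\frac12$. Hence $u\ge3.5$ and $c\le\sqrt{5.25}<2.5$, so (5) is an equality. Thus $x^*$ minimizes $F$, and its norm is $R_0=4\sqrt{k+1}$.

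Taking $p=\frac13$ in the definition of $h$ gives $h(t)-t/3\ge-\frac1{18}$. So (5) implies
$$\langle v_k,x_k\rangle\le\|x_k\|/3\quad\Longrightarrow\quad F(x)-F^*\ge\tfrac49\Delta_k.\tag{6}$$

### 3.4 Each stage reveals at most one level

We may assume that the algorithm makes exactly $(k+1)m$ queries. Split them into consecutive stages $0,\dots,k$ of $m$ queries each.

Let $f_i^{[j]}$ be (4) with every gate of index at least $j$ replaced by its function $c$. This function is convex. It depends only on $U_0,\dots,U_{j-1}$ and the single share $s_{j,i}$.

Consider the *ideal run*, in which queries of stage $j$ are answered using $f_i^{[j]}$. Call a stage-$j$ query with index $i$ and returned point $y$ *safe* if
$$\langle v_l,y_l\rangle\le\|y_l\|/3\quad\text{and}\quad|\langle s_{l+1,i},y_{l+1}\rangle|\le\gamma\|y_{l+1}\|/3\qquad(j\le l<k).$$
Call the output safe if $\langle v_k,\hat x_k\rangle\le\|\hat x_k\|/3$.

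We claim that each of these inequalities fails with probability at most $\max\{144/(d-n),\,9/(\gamma^2d)\}$. In stage $j$, the pair $(i,y)$ is independent of $U_{j+1},\dots,U_k$. So Lemma 2, with $I=\emptyset$, covers every inequality except the one involving $v_j$.

For that one, condition on the algorithm's random seed and on $U_0,\dots,U_{j-1}$. For a fixed set $I$, let $E_I$ be the event that the indices queried so far in stage $j$, including the current one, form exactly $I$. Both $E_I$ and the value of $y$ on $E_I$ are determined by $(s_{j,i})_{i\in I}$. Indeed, one can simulate the stage from these shares and abort if an index outside $I$ is requested.

The events $E_I$ with $|I|\le m$ partition the probability space. Applying Lemma 2 on each of them proves the claim for $v_j$. The same argument with $j=k$ applies to the output.

There are at most $2k(k+1)m+1$ inequalities, and $\gamma^2\ge1/(16n^2)$. So for some $d$ polynomial in $n$ and $k$, all queries and the output are safe with probability at least $0.99$.

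At a safe query, Lemma 3(iii) shows that $f_i=f_i^{[j]}$ near $y$. Thus $y$ is a local minimizer of $f_i+\chi$, and hence its unique global minimizer. The value and gradient at $y$ agree too. By induction, when all queries are safe, the real run equals the ideal run.

By (6), the real error is at least $\frac49\Delta_k$ with probability at least $0.99$. By averaging, this holds for some fixed $U_0,\dots,U_k$.

Finally, $\Delta_k=8^{-k}\gamma^{2\alpha_k}\ge8^{-k}\theta^2n^{-\alpha_k}$ and $H_0R_0^{1+\nu}\le80(k+1)$. After rescaling, the error is at least
$$\frac{1-m/n}{2880\,(k+1)\,8^k}\,HR^{1+\nu}n^{-\alpha_k}.$$
Since $2880(k+1)8^k<16^{k+3}$, Theorem 1(a) follows. ∎

The minimizer lies in the ball of radius $R$, so the bound also holds for the problem constrained to that ball. Since $f_i$ and $f_i^{[j]}$ agree on a neighborhood of each safe point, it also holds if the oracle returns any other local information about $f_i$.

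## 4. Proof of Theorem 1(b)

Start at $z=0$ and perform $k$ epochs. In each epoch, first compute and store all $\nabla f_i(z)$. Put $x_1=z$. For $t=1,\dots,m$, draw $i$ uniformly and set
$$g_t=\nabla f_i(x_t)-\nabla f_i(z)+\nabla F(z),\qquad x_{t+1}=\Pi(x_t-\eta_tg_t).$$
Here $\Pi$ projects onto the ball $\|x\|\le R$, and $\eta_t=\sqrt2R/(\sum_{l\le t}\|g_l\|^2)^{1/2}$. No move is made while the denominator is zero. At the end of the epoch, replace $z$ by the average of $x_1,\dots,x_m$. An epoch costs $n+m$ queries.

The algorithm commutes with rescaling, so assume $H=R=1$. The usual AdaGrad estimate is
$$\sum_t\langle g_t,x_t-x^*\rangle\le\frac2{\eta_m}+\frac12\sum_t\eta_t\|g_t\|^2\le3\Big(\sum_t\|g_t\|^2\Big)^{1/2}.\tag{7}$$

Choose $g_i^*\in\partial f_i(x^*)$ with $\sum_ig_i^*=0$. The Bregman gaps of the $f_i$ from $x^*$ to $x$ average to $F(x)-F^*$. By Lemma 1(a) and the concavity of $t^{2q}$,
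$$\frac1n\sum_i\|\nabla f_i(x)-g_i^*\|^2\le4(F(x)-F^*)^{2q}.$$

Put $e=\mathbb EF(z)-F^*$ and $e_+=\frac1m\sum_t\mathbb EF(x_t)-F^*$. By convexity, the next $z$ has expected error at most $e_+$. The vector $g_t$ equals $\nabla f_i(x_t)-g_i^*$ minus the centered version of $\nabla f_i(z)-g_i^*$. So the inequalities of Minkowski and Jensen give
$$\Big(\frac1m\sum_t\mathbb E\|g_t\|^2\Big)^{1/2}\le2e_+^q+2e^q.$$
Taking expectations in (7) yields $e_+\le12\max(e,e_+)^q/\sqrt m$.

Initially $e\le1$. Suppose inductively that $e\le144m^{-\alpha_j}$. If $e_+\ge e$, then
$$e_+\le(12/\sqrt m)^{1+\nu}\le144m^{-\alpha_{j+1}}.$$
Otherwise $e_+\le12\cdot144^qm^{-1/2-q\alpha_j}\le144m^{-\alpha_{j+1}}$, because $q\le\frac12$ and $\alpha_{j+1}=\frac12+q\alpha_j$. ∎

## 5. The high-accuracy lower bound

**Proposition 4.** Let $k\ge1$ be an integer. Every algorithm making at most $nk/2$ ordinary queries has, on some instance, error at least $\varepsilon_nk^{-(1+3\nu)/2}/288$ with probability at least $0.99$.

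*Proof.* Put $\sigma=1/(16k^{3/2})$. Independently for each $i$, draw uniformly random orthonormal vectors $w_{i,1},\dots,w_{i,k}\in\mathbb R^d$. Define
$$\phi_i(y)=\max\Big\{\max_{l\le k}\big(\langle w_{i,l},y\rangle-6l\sigma\big),\ 2\|y\|-3\Big\},$$
$$\tilde\phi_i(y)=\min_z\Big\{\phi_i(z)+\frac{\|z-y\|^2}{\sigma}\Big\}.$$
Let $f_i(x)=\tilde\phi_i(x_i)$ for $x\in(\mathbb R^d)^n$.

The function $\phi_i$ is convex and $2$-Lipschitz. Standard properties of the Moreau envelope give the following facts.

- The minimizing $z$ lies within distance $\sigma$ of $y$.
- $\tilde\phi_i\ge\phi_i-\sigma$, and the two functions have the same minimum and minimizers.
- $\nabla\tilde\phi_i$ has norm at most $2$ and is $(2/\sigma)$-Lipschitz. Hence it is $\nu$-Hölder with constant $H_0=32k^{3\nu/2}$.

Evaluating at $-k^{-1/2}\sum_lw_{i,l}$ gives $\min\phi_i\le-k^{-1/2}$. Every minimizer of $\phi_i$ thus has norm at most $3/2$, and we may take $R_0=\frac32\sqrt n$.

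In an ideal run, answer the $j$-th query to component $i$ after deleting the pieces $l>j$ from $\phi_i$. Let $y$ be block $i$ of the query point. The deletion does not change $\phi_i$ within distance $2\sigma$ of $y$ in either of the following cases.

- If $\|y\|\ge4$, the radial piece dominates there.
- If $|\langle w_{i,l},y\rangle|\le\sigma$ for all $l\ge j$, piece $j$ dominates all later pieces there.

In both cases the ideal answer equals the real answer.

In the ideal run, $y$ is determined by the seed, the other components, and $w_{i,1},\dots,w_{i,j-1}$. Given these, when $\|y\|<4$, each inequality in the second case fails with probability at most $16/(\sigma^2(d-k))$.

Likewise, the event that $i$ is queried fewer than $k$ times, and the output on that event, are determined without $w_{i,k}$. So for large $d$, with probability at least $0.99$, the two runs agree and every such $i$ satisfies $\|\hat x_i\|\ge4$ or $\langle w_{i,k},\hat x_i\rangle\ge-\sigma$. Either alternative gives
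$$f_i(\hat x)\ge-8k\sigma=-\frac1{2\sqrt k}.$$
At least $n/2$ components are queried fewer than $k$ times, so $F(\hat x)-F^*\ge1/(4\sqrt k)$. Rescaling finishes the proof. ∎

## 6. A solver that checks its own answer

The procedure TEST takes the following inputs:

- a ball $X$ of diameter $D$ and a point $z\in X$;
- a regularizer $\psi=\frac\lambda2\|\cdot\|^2$ with $\lambda\ge0$;
- a target $\xi>0$, an integer $K\ge1$, and numbers $b,\delta\in(0,1]$.

It does not use $\nu$, $H$ or $R$. Write $\Phi=F+\psi$, $\Phi^*=\min_X\Phi$, and $\ell_{i,x}(u)=f_i(x)+\langle\nabla f_i(x),u-x\rangle$. Put
$$\zeta=\frac{\delta^2\xi}{14},\qquad\tau=\frac{\delta\xi}2,\qquad A_j=\frac{D^2(j+b)^2}{\zeta K^2},\qquad S=A_K-A_0.$$

**Procedure.** Set $z_0=v=z$. For $j=0,\dots,K-1$, compute and store all $\ell_{i,z_j}$. Let $\ell_j$ be their average, and put $\eta=(A_{j+1}-A_j)/n$. Repeat the following steps $n$ times.

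1. Set $w=\arg\min_{u\in X}\{\eta(\ell_j+\psi)(u)+\frac12\|u-v\|^2\}$ and $x=(A_jz_j+n\eta w)/A_{j+1}$.
2. Draw $i$ uniformly. Set $g=\nabla f_i(x)-\nabla f_i(z_j)$ and $\hat\ell=\ell_j+\ell_{i,x}-\ell_{i,z_j}$.
3. Replace $v$ by $v_+=w-\eta g$.

Let $z_{j+1}$ be the average of these $n$ points $x$.

At the end, with sums taken over all $nK$ steps, compute
$$M=\frac1S\sum\eta\hat\ell,\qquad V=\frac1{S^2}\sum\eta^2\|g\|^2,\qquad\Gamma=\Phi(z_K)-\min_X(M+\psi).$$
Return $z_K$. *Accept* if $\Gamma\le\tau$ and $D\sqrt V\le\tau$, and *reject* otherwise. The total cost is at most $3nK$ queries.

**Lemma 5.**

(i) For all inputs, $\Pr(\text{accept and }\Phi(z_K)-\Phi^*>\xi)\le\delta$.

(ii) Let $\Delta=\Phi(z)-\Phi^*$. Then $\Pr(\text{reject})\le\delta$ provided that
$$14\,b^2\Delta\le\delta^2\xi K^2\qquad\text{and}\qquad504\,HD^{1+\nu}n^{-(1+\nu)/2}\le b^2\delta^2\xi K^{(1+3\nu)/2}.\tag{8}$$

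*Proof of (i).* Fix a minimizer $u^*$ of $\Phi$ on $X$. Let $\mathbb E_t$ denote expectation given the history before the index of step $t$ is drawn. At that step put
$$Y_t=\frac\eta S\big[\ell_{i,x}(u^*)-\ell_{i,z_j}(u^*)\big]_+,$$
and let $W=\sum_t(Y_t-\mathbb E_tY_t)$.

We bound the expression in brackets in two ways. First, it equals $\langle g,u^*-z_j\rangle-\beta$, where $\beta=f_i(z_j)-\ell_{i,x}(z_j)\ge0$. Hence
$$\sum_tY_t^2\le D^2V.\tag{9}$$
Second, it is at most $f_i(u^*)-\ell_{i,z_j}(u^*)$, which is nonnegative. Hence $\mathbb E_tY_t\le\frac\eta S(F(u^*)-\ell_j(u^*))$. Since $\sum\eta=S$, it follows that $M(u^*)-F(u^*)\le W$. Therefore
$$0\le\Phi(z_K)-\Phi^*\le\Gamma+W.\tag{10}$$

For $y\ge0$ we have $\exp(y-y^2/2)\le1+y$. Thus
$$\mathbb E_t\exp\Big(\frac{Y_t}\tau-\frac{Y_t^2}{2\tau^2}\Big)\le\exp\Big(\frac{\mathbb E_tY_t}\tau\Big),\qquad\text{so}\qquad\mathbb E\exp\Big(\frac W\tau-\frac{\sum_tY_t^2}{2\tau^2}\Big)\le1.$$
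On the event in (i), (9) and (10) show that the last exponent exceeds $2/\delta-3/2$. By Markov's inequality, the event has probability at most $\exp(3/2-2/\delta)\le\delta$.

*Proof of (ii).* Fix a step of epoch $j$ and any $u\in X$. The optimality of $w$ and the definition of $v_+$ give
$$\eta(\ell_j+\psi)(w)\le\eta(\ell_j+\psi)(u)+\tfrac12\|v-u\|^2-\tfrac12\|w-u\|^2,$$
$$\eta\langle g,w-u\rangle=\tfrac12\|w-u\|^2-\tfrac12\|v_+-u\|^2+\tfrac12\eta^2\|g\|^2.$$
By convexity and $\hat\ell(z_j)=F(z_j)-\beta$,
$$A_{j+1}(\hat\ell+\psi)(x)\le A_j(\Phi(z_j)-\beta)+n\eta(\hat\ell+\psi)(w).$$
The affine function $\hat\ell-\ell_j$ has gradient $g$. Combining the three displays gives
$$\frac{A_{j+1}(\hat\ell+\psi)(x)-A_j\Phi(z_j)}n\le\eta(\hat\ell+\psi)(u)+\frac{\|v-u\|^2-\|v_+-u\|^2}2+\frac{\eta^2\|g\|^2}2-\frac{A_j\beta}n.\tag{11}$$

Put $\omega=\zeta/K$ and $r=6D/(b\sqrt nK^{3/2})$. The second condition in (8) implies $Hr^{1+\nu}\le\omega$. Lemma 1(b) and the definition of $A_j$ give, respectively,
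$$\|g\|^2\le\frac{\zeta b^2nK^2}{9D^2}(\beta+\omega),\qquad n^2\eta^2\le\frac{9D^2}{\zeta b^2K^2}A_j.$$
So $\eta^2\|g\|^2\le A_j(\beta+\omega)/n$. The last two terms of (11) therefore sum to at most $A_j\omega/n-\eta^2\|g\|^2/2$.

Sum (11) over all steps. The result holds pathwise for every $u\in X$, so we may take $u$ to minimize $M+\psi$. Now take expectations. We have $\mathbb E_t\hat\ell(x)=F(x)$, and $\Phi(z_{j+1})$ is at most the average of $\Phi(x)$ over epoch $j$. Telescoping gives
$$A_K\mathbb E\Phi(z_K)-A_0\Phi(z)+\tfrac12S^2\,\mathbb EV\le S\,\mathbb E\min_X(M+\psi)+\tfrac12D^2+\omega\sum_{j<K}A_j.$$

We have $S\ge D^2/\zeta$, $A_j\le S$ for $j<K$, and $A_0\le b^2S/K^2$. The first condition in (8) then gives $A_0(\Phi(z)-\Phi(z_K))\le A_0\Delta\le S\zeta$. Dividing by $S$, we obtain
$$\mathbb E\Gamma+\tfrac12S\,\mathbb EV\le\tfrac52\zeta.$$

By (10) and $\mathbb EW=0$, we have $\mathbb E\Gamma\ge0$. Hence $D^2\mathbb EV\le5\zeta^2$. By (9) and the orthogonality of martingale increments, $\mathbb EW^2\le5\zeta^2$. Also, (10) gives $\Gamma_+\le\Gamma+|W|$. Therefore
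$$\mathbb E\big[\Gamma_++D\sqrt V\big]\le\big(\tfrac52+2\sqrt5\big)\zeta<7\zeta=\delta\tau.$$
Markov's inequality proves (ii). ∎

## 7. Proof of Theorem 2

Put $Z_k=n^{(1+\nu)q^k/2}$, so that $HR^{1+\nu}n^{-\alpha_k}=\varepsilon_nZ_k$. Since $q\le\frac12$, we have $Z_k\ge Z_{k+1}^2$. Also $Z_n\le2$, so $k_*\le n$.

**Upper bound.** Run the algorithm of Theorem 1(b) with $k=k_*$ and $m=\lceil n/k_*\rceil$. This costs at most $n(k_*+2)$ queries. By Markov's inequality, with probability at least $0.9$ the error is at most $1440\,k_*(2\varepsilon_n+\varepsilon)$.

Then apply TEST twice in succession on the ball $\|x\|\le R$, with $\psi=0$, $b=1$ and $\delta=1/20$.

1. In the first call, take $\xi=2\varepsilon_n+\varepsilon$ and $K=\lceil C\sqrt{k_*}\rceil$.
2. In the second call, take $\xi=\varepsilon$ and $K=\lceil C(1+K_*)\rceil$.

For a large absolute constant $C$, (8) holds in each call if the preceding stage succeeded. For the second call this uses $\varepsilon_n/\varepsilon=K_*^{(1+3\nu)/2}\le(1+K_*)^2$. By Lemma 5, each call then misses its target with probability at most $0.1$. The total failure probability is at most $0.3$, which proves the upper bounds.

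**Lower bound.** Theorem 1(a) with $k=0$ and $m=\lfloor n/2\rfloor$ gives $N^*\ge n/2$. If $K_*\ge300^2$, apply Proposition 4 with $k=\lfloor K_*/300^2\rfloor$. Together these give $N^*=\Omega(n(1+K_*))$.

Let $j=\lceil\log_2(5k_*+14)\rceil$. It remains to prove $N^*\ge n(k_*-j-2)$, and we may assume $k_*>j$. Put $k=k_*-1-j$ and $m=\lfloor n(1-1/k_*)\rfloor$. By the minimality of $k_*$,
$$Z_k\ge Z_{k_*-1}^{\,2^j}>\Big(2+\frac\varepsilon{\varepsilon_n}\Big)^{2^j}\ge2^{5k_*+13}\frac\varepsilon{\varepsilon_n}.$$
Since $1-m/n\ge2^{-k_*}$, the error in Theorem 1(a) exceeds $\varepsilon$. Hence
$$N^*>(k_*-j)m\ge n(k_*-j)-n-k_*\ge n(k_*-j-2).$$
This is the refined lower bound. Together with $N^*\ge n/2$, it gives $N^*=\Omega(nk_*)$. ∎

## 8. Proof of Theorem 3

The algorithm keeps the best point at which it has evaluated $F$. These points include $0$ and all outputs of TEST. All balls below are centered at $0$.

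For the analysis only, define $\rho$ by $H\rho^{1+\nu}n^{-(1+\nu)/2}=\varepsilon$. The left side of the second condition in (8) is then $504\,\varepsilon(D/\rho)^{1+\nu}$. With $p=2(1+\nu)/(1+3\nu)\in[1,2]$, we have $(R/\rho)^p=K_*$.

Say that a call of TEST *errs* if it accepts a point that misses its target, or if it rejects although (8) holds. By Lemma 5, a call errs with probability at most $2\delta$, conditionally on the past.

### 8.1 Good states

Let $F_\lambda=F+\frac\lambda2\|\cdot\|^2$, with minimizer $x_\lambda$. Comparison with $x^*$ gives $\|x_\lambda\|\le R$. For $\lambda'<\lambda$, monotonicity of $\partial F$ and Cauchy–Schwarz give
$$(\lambda\|x_\lambda\|-\lambda'\|x_{\lambda'}\|)(\|x_\lambda\|-\|x_{\lambda'}\|)\le0.$$
Consequently,
$$\|x_\lambda\|\le\|x_{\lambda'}\|\le(\lambda/\lambda')\|x_\lambda\|.\tag{12}$$

For a *state* $(z,\lambda)$, put
$$r=\sqrt{\|z\|^2+\varepsilon/\lambda},\qquad r_\lambda=\sqrt{\|x_\lambda\|^2+\varepsilon/\lambda},\qquad\mu=\lambda\rho^2/\varepsilon.$$
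The algorithm can compute $r$. Call the state *good* if $F_\lambda(z)-\min F_\lambda\le\lambda r_\lambda^2/8$.

In a good state, strong convexity gives $\|z-x_\lambda\|\le r_\lambda/2$. Hence
$$\tfrac12r_\lambda\le r\le\tfrac32r_\lambda,\qquad F_\lambda(z)\le F(u)+\tfrac\lambda2(\|u\|^2+r^2)\quad\text{for all }u.\tag{13}$$
A good state also satisfies $F(z)-F^*\le\lambda R^2/2+(\lambda R^2+\varepsilon)/8$. So
$$\lambda R^2\le\varepsilon\quad\Longrightarrow\quad F(z)-F^*\le\varepsilon.\tag{14}$$

If $\nabla F(0)=0$, the algorithm stops. Otherwise it starts with $z=0$ and $\lambda=4\|\nabla F(0)\|^2/\varepsilon$. This state is good, since its gap is at most $\|\nabla F(0)\|^2/(2\lambda)=\varepsilon/8$. Because $\|\nabla F(0)\|\le HR^\nu$, it satisfies $\lambda R^2\le4T^2\varepsilon$.

For $Q\ge2^{20}$, define STEP$(Q)$ as follows. Call TEST from $z$ on the ball of radius $2Qr$, with regularization parameter $\lambda/Q$ and
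$$\xi=\frac{\lambda r^2}{18Q},\qquad K=1,\qquad b=Q^{-3},\qquad\delta=Q^{-1}.$$
If it accepts, replace $z$ by its output and $\lambda$ by $\lambda/Q$. Otherwise keep the state.

**Lemma 6.** Suppose STEP$(Q)$ starts in a good state and does not err. Then it ends in a good state. If $\mu\ge Q^{24}$ at the start, it accepts.

*Proof.* By (12) and (13), the ball contains $x_{\lambda/Q}$, and $\xi\le(\lambda/Q)\,r_{\lambda/Q}^2/8$. This proves the first claim.

For the second, we check (8). By (13), $\Delta\le3\lambda Q^2r^2$, so the first condition holds when $Q\ge756$.

Put $a=r\sqrt{\lambda/\varepsilon}\ge1$. Then $(r/\rho)^{1+\nu}=(a/\sqrt\mu)^{1+\nu}\le a^2Q^{-12}$. Since $D=4Qr$,
$$504\,\varepsilon(D/\rho)^{1+\nu}\le8064\,\lambda r^2Q^{-10}\le\frac{\lambda r^2}{18Q^9}=b^2\delta^2\xi.$$
This is the second condition. ∎

### 8.2 Phase 1: finding the regularization

Let $Q_j=2^{20\cdot2^j}$.

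1. Perform STEP$(Q_0)$, STEP$(Q_1),\dots$ until the first rejection, say at index $J$.
2. For $j=J-1,\dots,0$, perform STEP$(Q_j)$ exactly $24$ times.

Each $Q_j$ is used at most $25$ times. So some call in this phase errs with probability at most $50\sum_j1/Q_j<0.01$. Assume that none does. Then all states are good.

If part 1 accepts a step with $Q_j\ge4T^2$, then (14) applies. In this case an $\varepsilon$-optimal point is found within $O(\log\log(16+T))$ calls.

Otherwise $J=O(\log\log(16+T))$, and Lemma 6 gives $\mu<Q_J^{24}$ at the rejection. Suppose level $j$ of part 2 starts with $\mu<Q_{j+1}^{24}=Q_j^{48}$. Each call divides $\mu$ by $Q_j$ as long as $\mu\ge Q_j^{24}$, and $\mu$ never increases. So that level ends with $\mu<Q_j^{24}$.

Thus Phase 1 ends after $O(n\log\log(16+T))$ queries, in a good state with $\mu\le C_1^2$, where $C_1=Q_0^{12}$. By (14), we may assume $\lambda R^2>\varepsilon$. Then (13) and $r\ge\sqrt{\varepsilon/\lambda}$ give
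$$\rho/C_1\le r\le3R.\tag{15}$$

### 8.3 Phase 2: finding the radius

Keep $z$ and $r$ fixed from now on, and condition on Phase 1. Set $y_0=0$. In round $t=0,1,\dots$, call TEST from $z$ on the ball of radius $2^{y_t}r$, with
$$\psi=0,\qquad\xi=\varepsilon,\qquad K=2^t,\qquad b=1,\qquad\delta=2^{-19}.$$
If it accepts, set $y_{t+1}=y_t+2$. If it rejects, set $y_{t+1}=\max(y_t-1,0)$.

Because the radius can move in both directions, the search recovers from earlier errors. This lets us keep $\delta$ constant and lose no logarithmic factor.

**When (8) holds.** Put $B=2^{y_t}r/\rho$, so $B\ge1/C_1$ and $B\le C_1B^p$. By (13), $\Delta\le\lambda4^{y_t}r^2\le C_1^2\varepsilon B^2$. Hence there is an absolute constant $C_2>C_1^2$ such that (8) holds whenever $2^t\ge C_2B^p$. Equivalently, it holds whenever
$$y_t\le\sigma_t:=\log_2(\rho/r)+(t-\log_2C_2)/p.$$
By (15), $\sigma_0<0$.

Let $y^*$ be the least nonnegative integer with $2^{y^*}r\ge R$. Then $2^{y^*}r\le3R$. Let $t^*\ge1$ be the least integer with $\sigma_{t^*}\ge y^*+3$. Then
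$$2^{t^*}\le2C_2(24R/\rho)^p=O(K_*).$$
So rounds $0,\dots,t^*-1$ cost $O(nK_*)$ queries in total.

**Few errors.** Let $E$ be the event that, for every $1\le j\le t^*$, at most $j/3$ of the rounds $t^*-j,\dots,t^*-1$ err. Each round errs with conditional probability at most $2^{-18}$. Therefore
$$\Pr(E^c)\le\sum_{j\ge1}2^j(2^{-18})^{j/3}=\frac1{31}.$$
Assume that $E$ holds. Suppose, for a contradiction, that no round before $t^*$ returns an $\varepsilon$-optimal point. Then, among these rounds, every acceptance with $y_t\ge y^*$ is an error, because the ball contains $x^*$.

**An upper bound on $y_{t^*}$.** Let $s\le t^*$ be the last index with $y_s\le y^*+1$, and suppose $s<t^*$. All rounds $s,\dots,t^*-1$ then have $y_t\ge y^*$, so at most a third of them accept. Round $s$ accepts, and every later rejection lowers $y_t$ by exactly $1$. Hence $y_{t^*}\le y_s$, contradicting the choice of $s$. So $y_{t^*}\le y^*+1$.

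**A lower bound on $y_{t^*}$.** Now let $s\le t^*$ be the last index with $y_s>\sigma_s$. It exists because $\sigma_0<0$, and $s<t^*$ by the upper bound. Rounds $s+1,\dots,t^*-1$ satisfy (8), so at most a third of them reject. Together they raise $y_t$ by at least $t^*-1-s$. Since $\sigma_t$ has slope $1/p\le1$,
$$y_{t^*}>(\sigma_s-1)+(t^*-1-s)\ge\sigma_{t^*}-2\ge y^*+1.$$
This contradicts the upper bound.

The total failure probability is at most $0.01+1/31<0.1$. The total cost is $O(n\log\log(16+T)+nK_*)$, and $nK_*=(n^\nu T)^{2/(1+3\nu)}$. ∎

## 9. Scope

The lower bounds use dimension polynomial in $n$ and the number of passes. They do not address fixed small dimension. Proximal queries are covered by Theorem 1(a), but not by Proposition 4.

The algorithm of Theorem 3 takes $\varepsilon$ as input, as Nesterov's universal method does. It reaches the target within the stated cost but does not certify that it has done so. Its constants are large, and I make no claim about practical performance. I do not know whether its $n\log\log T$ term is necessary for parameter-free methods when $\nu=0$ or $\varepsilon\gg\varepsilon_n$.
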